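# Monopoles with a prescribed Higgs profile, and magnetic bags with optimal error

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let φ be a non-negative function on ℝ³ such that 1 − φ is the Newton potential of a compactly supported measure of mass N. A charge N solution to the SU(2) Bogomolny equations is constructed whose Higgs norm agrees with φ to within κ/t at every length scale t, with κ an absolute constant. For the round magnetic bag this removes all logarithms from a theorem of Taubes, and the resulting error $N^{-1/2}$ is proved to be optimal. The optimal error is also found for every bag with Lipschitz boundary, and all large charge limits of the Higgs norm are identified.

## 1. Introduction

This note approximates arbitrary abelian configurations by true solutions to the SU(2) Bogomolny equations and determines the size of the error. The motivating examples are Bolognesi's magnetic bags [Bol]; see also [LW], [M] and [HPS]. In a bag of charge N, the Higgs field nearly vanishes on a region of diameter comparable to N, and the solution is nearly abelian outside a wall of thickness comparable to $N^{1/2}$.

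Two existence theorems precede the ones given here. Taubes [T] treated the round bag, with an error of order $N^{-1/2}(\ln N)^{21}$ in the Higgs norm. Sun and Wang [SW] proved Bolognesi's conjecture for finitely many nested smooth surfaces with non-negative charge densities. They use a diagonal argument, which gives no rate of convergence. (A footnote in [SW] mentions, as unverified, rates of $N^{-1/2}$ and $N^{-1/40}$ away from the surfaces.) The theorems below allow any charge distribution and any N. They give the rate $N^{-1}$ away from the charge, and rates with matching lower bounds across it.

Parts 1–3 of this introduction fix the terminology. Part 4 states the theorems and Part 5 describes the proofs.

*Part 1*: Let A be a connection on the product SU(2) bundle over ℝ³ and Φ a map to 𝔰𝔲(2), with the inner product −2 trace(𝔞𝔟). A *monopole* is a smooth solution to

$$*F_A=d_A\Phi\qquad\text{and}\qquad \lim_{|x|\to\infty}|\Phi|=1. \tag{1.1}$$

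Every monopole has $\int|F_A|^2=4\pi N$ for an integer N ≥ 0, its *charge*; see [JT] and Sections 1 and 2d of [T]. Write σ = Φ/|Φ| where Φ ≠ 0. The left equation in (1.1) is invariant under the rescaling $\Phi(x)\mapsto t\Phi(tx)$, with A pulled back. It implies that $d_A^\dagger d_A\Phi=0$. Hence |Φ| is subharmonic, and

$$\Delta|\Phi|^2=2|F_A|^2,\qquad \Delta|\Phi|=|\Phi|\,|d_A\sigma|^2\ \text{ where }\Phi\neq0. \tag{1.2}$$

*Part 2*: For a finite positive measure μ, put $U^\mu(x)=\int|x-y|^{-1}d\mu(y)$. A *profile of charge N* is a function $\phi=1-U^\mu$ with φ ≥ 0 and μ(ℝ³) = N. The Higgs norm of a charge N monopole is such a profile (Lemma 2.1).

Let $M_tf(x)$ be the mean of f over the sphere of radius t about x. Two functions f and f′ of the form $1-U^\mu$ are called *c-close* when

$$f\le M_tf'+c/t\quad\text{and}\quad f'\le M_tf+c/t\qquad\text{on }\mathbb R^3,\text{ for all }t>0. \tag{1.3}$$

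*Part 3*: Following [T], associate three radii to a monopole and a number ε ∈ (0,1):

- $r_\varepsilon$ is the supremum of the r with |Φ| < ε where |x| < r.
- $\hat r_\varepsilon$ is the supremum of the r with $M_r|\Phi|(0)<\varepsilon$.
- $R_\varepsilon$ is the infimum of the R with |Φ| > ε where |x| > R.

The a priori bounds in [T] include $r_\varepsilon<N(1-\varepsilon)^{-1}$ and $\hat r_\varepsilon<N(1-\varepsilon)^{-2}$, and a lower bound of about $N(1-\varepsilon)^{-1}$ for $R_\varepsilon$ when εN is large. Theorem 1.4 of [T] gives monopoles that nearly attain these bounds for ε of order $N^{-1/2}(\ln N)^{21}$. Their zeros lie in a shell of thickness $O(N^{1/2}(\ln N)^{16})$.

*Part 4*: The main theorem is a converse to Lemma 2.1.

**Theorem 1.1**: *There is a constant κ > 1 for which the following holds. Let N ≥ 1 be an integer, and let φ be a profile of charge N whose measure has compact support. Let δ be the distance to that support. Then there is a monopole of charge N such that:*

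- *|Φ| is κ-close to φ.*
- *Where δ > 0, one has $\big||\Phi|-\phi\big|\le\kappa\delta^{-1}$ and $|F_A|\le|d\phi|+\kappa\delta^{-2}$.*
- *Where φδ ≥ κ, one has Φ ≠ 0, $\ |*F_A-\sigma\,d\phi|\le\kappa\delta^{-2}$ and $|[\sigma,F_A]|\le\kappa\delta^{-2}e^{-\phi\delta/\kappa}$.*

In particular, suppose that $\phi(x)=\phi_*(x/N)$ with $\phi_*$ fixed. Then $|\Phi|(Nx)-\phi_*(x)=O(N^{-1})$ on compact sets that avoid the charge of $\phi_*$. This covers the iterated bags of [SW] and the clusters of [M]. The next theorem treats the round bag.

**Theorem 1.2**: *There is a constant κ > 1 for which the following holds. Let N ≥ 4 and $v\in[0,N^{-1/2}]$, and let δ be the distance to the sphere |x| = N/(1−v). There is a monopole of charge N with*

$$\Big||\Phi|-\max\big(v,\,1-N/|x|\big)\Big|\le\frac{\kappa}{N^{1/2}+\delta},$$

*and with these further properties:*

- *If $v=N^{-1/2}$, then Φ ≠ 0 and $|[\sigma,F_A]|\le\kappa\delta^{-2}\exp(-\delta/\kappa N^{1/2})$ where $\delta\ge\kappa N^{1/2}$.*
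- *If v = 0, then for every ε ∈ (0,1), each of $r_\varepsilon$, $\hat r_\varepsilon$ and $R_\varepsilon$ is within $\kappa\varepsilon^{-1}(1-\varepsilon)^{-1}$ of $N(1-\varepsilon)^{-1}$.*

The first case gives the conclusions of Theorem 1.4 in [T] with no powers of ln N. In the second case, a single monopole has all three radii asymptotic to $N(1-\varepsilon)^{-1}$ throughout the range εN ≫ 1.

A *bag* will mean a compact set Ω of capacity 1 that is regular for the Dirichlet problem. It determines a continuous profile $\phi_\Omega$ of charge 1 that vanishes on Ω and has its measure on ∂Ω. Let ω(t) be the maximum of $\phi_\Omega$ within distance t of Ω. Set

$$e_N=\inf_{t>0}\Big(\omega(t)+\frac1{Nt}\Big),\qquad E_N=\inf\ \sup_x\big||\Phi|(Nx)-\phi_\Omega(x)\big|,$$

where the second infimum is over all monopoles of charge N.

**Theorem 1.3**: *There is an absolute constant κ such that $E_N\le\kappa e_N$ for every bag and every N ≥ 1. If Ω is the closure of a Lipschitz domain, then also $E_N\ge c_\Omega e_N$ with $c_\Omega>0$ independent of N. If the boundary is C², then $E_N$ lies between two positive multiples of $N^{-1/2}$.*

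**Theorem 1.4**: *A function is an $L^1_{loc}$ limit of functions $x\mapsto|\Phi_N|(Nx)$, for monopoles with charges N → ∞, if and only if it agrees almost everywhere with a profile $\phi=1-U^\nu$ of charge at most 1. If ν is a compactly supported probability measure, then for each N ≥ 1 some charge N monopole obeys*

$$\int_B\big||\Phi|(Nx)-\phi(x)\big|\,dx\le\kappa N^{-2/3}$$

*for all unit balls B, with κ absolute. The order $N^{-2/3}$ cannot be improved if ν has, on some ball, a density between two positive constants.*

These results rest on a gluing theorem whose constant does not depend on N. For a finite set Θ ⊂ ℝ³ and p ∈ Θ, put

$$\phi_\Theta(x)=1-\sum_{q\in\Theta}\frac1{|x-q|},\qquad r_p=1-\sum_{q\in\Theta-p}\frac1{|p-q|},\qquad \rho(x)=\operatorname{dist}(x,\Theta).$$

**Theorem 1.5**: *There is a constant K > 1 for which the following holds. Let Θ be a set of N ≥ 1 points such that*

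$$r_p\,|p-q|\ge K\quad\text{for all distinct }p,q\in\Theta. \tag{1.4}$$

*Then there is a monopole of charge N such that:*

- *|Φ| is 1-close to $\phi_\Theta$, and $\big||\Phi|-\phi_\Theta\big|\le1/\rho$.*
- *At points with $|x-p|\ge K/r_p$ for all p ∈ Θ, one has Φ ≠ 0, $\ \big|d|\Phi|-d\phi_\Theta\big|\le K\rho^{-2}$ and $|[\sigma,F_A]|\le K\rho^{-2}e^{-\phi_\Theta\rho/K}$.*

Condition (1.4) says that each constituent monopole is smaller than its distance to the others. It is the consistency condition that Manton uses heuristically in [M].

Two things are not decided here. The lower bound in Theorem 1.3 is not proved for bags without interior, such as the disc. Also, the decay $\delta^{-1}$ in Theorem 1.2 is not claimed to be optimal far from the wall.

*Part 5*: The gluing scheme and the use of norms weighted by a Green's function come from [T] and [JT]. The new step is to use the Green's function of −Δ plus a potential carried by the monopole cores. Each core then absorbs the error made near it, so errors do not accumulate over Θ. This screening effect is reminiscent of [RT].

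The set Θ is obtained from a subharmonic regularization of φ, followed by iterated rounding in the manner of Beck and Fiala [BF]. Theorem 1.1 can be viewed as an analog of Yulmukhametov's approximation of subharmonic functions by logarithms of moduli of entire functions [Y].

Section 2 proves the lower bounds. Section 3 builds an approximate solution and chooses Θ. Section 4 proves the existence statements, given a linear estimate that is established in Section 5. Throughout, $c_0>1$ denotes an absolute constant that may increase from one appearance to the next, and B(x,t) is the open ball of radius t about x.

## 2. Constraints on the Higgs field

### a) Profiles

If $f=1-U^\mu$, then Newton's theorem gives

$$M_tf(x)=1-\int\frac{d\mu(y)}{\max(t,|x-y|)},\qquad M_tf(x)-f(x)=\int\Big(\frac1{|x-y|}-\frac1t\Big)_+d\mu(y). \tag{2.1}$$

Thus $t(1-M_tf)\to\mu(\mathbb R^3)$ as t → ∞. Moreover, the convolution of f with a radial probability measure supported in the closed radius t ball lies between f and $M_tf$. In particular $M_{t/2}M_{t/2}f\le M_tf$. So if f is c-close to f′ and f′ is c′-close to f″, then f is 2(c+c′)-close to f″.

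**Lemma 2.1**: *The Higgs norm of a charge N monopole is a profile of charge N. In particular $\hat r_\varepsilon\le N(1-\varepsilon)^{-1}$.*

*Proof*: The functions 1 − |Φ| and 1 − |Φ|² are superharmonic and tend to zero at infinity, so both are Newton potentials. By (1.2), the measure of the second has mass 2N. Their ratio tends to 2 at infinity, so the measure of the first has mass N. Now (2.1) gives $M_r|\Phi|\ge1-N/r$, which bounds $\hat r_\varepsilon$. ∎

The measure of |Φ| is denoted by $\mu_\Phi$.

### b) Compactness

Consider a sequence of solutions to $*F_A=d_A\Phi$ on a ball, with |Φ| uniformly bounded. Testing (1.2) against a cutoff function bounds $\int|F_A|^2$ on smaller balls. In dimension 3, Uhlenbeck's theorem [U] turns such a bound into local Coulomb gauges with uniform $L^2_1$ bounds. Elliptic bootstrapping then gives a subsequence that converges smoothly, modulo gauge, on smaller balls. One consequence, after rescaling, is that

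$$|\Phi|\le c/t\ \text{ on }B(x,t)\quad\Longrightarrow\quad|F_A|(x)\le C(c)\,t^{-2}. \tag{2.2}$$

**Lemma 2.2**: *Given θ ∈ (0,1), there is $c_\theta\in(0,\frac12)$ such that no solution to $*F_A=d_A\Phi$ on B(0,4) has all of the following properties: |Φ| ≤ 5 everywhere; $|\Phi|\le c_\theta$ on a radius θ ball inside B(0,1); and |Φ| ≥ ½ at some point with |x| ≤ 1.*

*Proof*: Otherwise a limit of such solutions has Φ = 0 on an open set but not identically. Since $d_A^\dagger d_A\Phi=0$, this contradicts unique continuation [A]. ∎

### c) The lower bound in Theorem 1.3

Fix y ∈ ℝ³. The function $\phi_\Omega(\cdot+y)-\phi_\Omega$ is subharmonic off Ω, is at most ω(|y|) on Ω, and tends to zero at infinity. It is therefore at most ω(|y|) everywhere. Thus ω is subadditive.

Define $t=t_N$ by Ntω(t) = 1. Then $t\le t_1$ and $e_N\le2\omega(t)$. Choose $x_0\in\Omega$ within distance t of a point where $\phi_\Omega=\omega(t)$. Because Ω is the closure of a Lipschitz domain, $\Omega\cap B(x_0,t)$ contains a ball of radius θt, with θ depending only on Ω. The function $y\mapsto\phi_\Omega(x_0+ty)/\omega(t)$ is at most 4 on B(0,4). It vanishes on a radius θ ball in B(0,1), and it equals 1 at a point with |y| ≤ 1.

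Suppose a monopole had error at most $c_\theta\omega(t)$. Its rescaling $Nt\,\Phi(Nx_0+Nty)$ would then contradict Lemma 2.2. Hence $E_N\ge\frac12c_\theta e_N$.

Subadditivity gives $\omega(t)\ge\frac12\omega(1)t$ for t ≤ 1. If ∂Ω is C², then each boundary point lies on a closed ball in Ω of a fixed radius a. Comparison with $1-a/|x-z|$, where z is the center of that ball, gives ω(t) ≤ t/a. So $e_N$ is comparable to $N^{-1/2}$ in this case.

### d) The lower bound in Theorem 1.4

Choose a ball B, of radius at most 1, and a > 0 such that on B one has φ ≥ a and the density of ν lies in [a, 1/a]. In this subsection C may depend on a and B. Put $\phi_N=\phi(\cdot/N)$ and $T=\theta N^{2/3}$, with θ small and fixed and N large. The claim is that every monopole obeys

$$\int_{B(x,4T)}\big||\Phi|-\phi_N\big|\ge\theta^4T^2\qquad\text{whenever }B(x,4T)\subset NB. \tag{2.3}$$

Summing (2.3) over $C^{-1}(N/T)^3$ disjoint balls and rescaling gives the lower bound $C^{-1}\theta^3N^{-2/3}$.

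Suppose that (2.3) fails. The measure of $\phi_N$ has density comparable to $N^{-2}$ on NB. Testing $\Delta(|\Phi|-\phi_N)$ against cutoff functions at scale T therefore gives, for θ small,

$$\mu_\Phi(B(x,T))\ge C^{-1}\theta^3,\qquad\mu_\Phi(B(x,3T))\le C\theta^3. \tag{2.4}$$

Let y ∈ B(x,2T). Then $M_T|\Phi|(y)$ is at least the mean of |Φ| over B(y,T), and so at least 3a/4. By (2.1) and (2.4), $M_T|\Phi|(y)-M_\theta|\Phi|(y)\le C\theta^2$. By (2.2), $|d|\Phi||\le c_0$, so $M_\theta|\Phi|(y)-|\Phi|(y)\le c_0\theta$. Hence |Φ| ≥ a/2 on B(x,2T).

Now (1.2) and (2.4) give a radius R ∈ [T,2T) for which the integral of $|d_A\sigma|^2$ over ∂B(x,R) is at most Cθ³/T. Where Φ ≠ 0, the 2-form $*d|\Phi|=\langle\sigma F_A\rangle$ differs by at most $c_0|d_A\sigma|^2$ from a closed form, namely the curvature of the U(1) reduction defined by σ; see (2.9) in [T]. Stokes' theorem gives $\mu_\Phi(B(x,R))\le C\theta^3/T$. This contradicts (2.4) when N is large.

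## 3. A pair that almost solves (1.1)

In Sections 3a, 3b, 4a–d and 5, the number K is large and $c_0$ does not depend on it.

### a) The Prasad–Sommerfield solution

Let $\xi_1,\xi_2,\xi_3$ be an orthonormal basis of 𝔰𝔲(2) with $[\xi_i,\xi_j]=-\varepsilon_{ijk}\xi_k$. Given p ∈ ℝ³ and r > 0, write n = (x−p)/|x−p|, s = r|x−p| and $\hat\sigma=n_i\xi_i$. The pair

$$\Big(r\big(\tfrac1s-\tfrac1{\sinh s}\big)\varepsilon_{ijk}n_i\,dx_j\,\xi_k,\ \ r\big(\coth s-\tfrac1s\big)\hat\sigma\Big) \tag{3.1}$$

is a smooth solution to $*F_A=d_A\Phi$ [PS]. Replacing 1/sinh s by 0 and coth s by 1 gives the Dirac solution on ℝ³ − p, for which $\hat\sigma$ is parallel. Write (3.1) as the Dirac solution plus $\mathfrak d$. Then $|\mathfrak d|\le c_0re^{-s}$ where s ≥ 1.

### b) Gluing

Assume (1.4). Near p ∈ Θ, take $r=r_p$ in the preceding notation. The balls $s<K/2$ about the points of Θ are disjoint. Let $B_p$ be the ball s < K/4, and call the ball s < 1 the *core*. Define

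$$\ell(x)=\min_{p\in\Theta}\big(|x-p|+r_p^{-1}\big).$$

This function is 1-Lipschitz and ℓ ≥ ρ. On $B_p$ it equals $(1+s)/r_p$. Write $\phi_\Theta=r_p-|x-p|^{-1}+\eta_p$. Then $\eta_p$ is harmonic where s < K, and $\eta_p(p)=0$.

**Lemma 3.1**: *The function $\phi_\Theta$ is positive outside the balls s < 2. On $B_p$ one has $|d\eta_p|\le c_0r_p^2/K$. Outside the balls $B_p$ one has $\phi_\Theta\ge K/(20\rho)$.*

*Proof*: Suppose that the infimum of $\phi_\Theta$ outside the balls s < 2 is −a ≤ 0. It is attained at a point x on the sphere s = 2 about some p. The harmonic function $r_p+\eta_p+a$ is positive on the sphere s = K/2, and hence inside it. By Harnack's inequality, its value at x is at least $(1-12/K)(r_p+a)\ge\frac34r_p$. Thus $\phi_\Theta(x)+a\ge\frac14r_p$, a contradiction.

It follows that $r_p+\eta_p>0$ where s < K/2. The gradient estimate for positive harmonic functions gives the bound on $d\eta_p$. Harnack's inequality gives $\phi_\Theta\ge r_p/5=K/(20\rho)$ on $\partial B_p$. The function 1/ρ is a maximum of harmonic functions, so it is subharmonic off Θ. The maximum principle gives the last assertion. ∎

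Let $\alpha_p$ be the radial primitive of $*d\eta_p$ on $B_p$, and put $\mathfrak k=(\alpha_p\hat\sigma,\eta_p\hat\sigma)$. Then $|\mathfrak k|\le c_0r_ps/K$, and the Dirac solution plus $\mathfrak k$ solves $*F_A=d_A\Phi$. Fix two cutoff functions of s with values in [0,1]:

- $\chi_1$ is 0 for s ≤ 1 and 1 for s ≥ 2, with $|\chi_1'|\le c_0$.
- $\chi_2$ is 1 for s ≤ K/8 and 0 for s ≥ K/5, with $|\chi_2'|\le c_0/K$.

On $B_p$, define $(A_G,\Phi_G)$ to be the Dirac solution plus $\chi_1\mathfrak k+\chi_2\mathfrak d$. It equals (3.1) on the core.

The closed form $*d\phi_\Theta$ has periods in 4πℤ. So there is a reducible pair on ℝ³ − Θ with a parallel unit section $\hat\sigma$, Higgs field $\phi_\Theta\hat\sigma$ and curvature $\hat\sigma*d\phi_\Theta$. On the simply connected shell K/5 < s < K/4 it is isomorphic to the pair just defined, because the two U(1) curvatures agree. Use it to extend $(A_G,\Phi_G)$ over ℝ³. The resulting bundle is trivial, as are all bundles on ℝ³.

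Put $g=*F_{A_G}-d_{A_G}\Phi_G$. For h = (𝔞,η), let $h\#h=*(\mathfrak a\wedge\mathfrak a)-[\mathfrak a,\eta]$, and extend # to a symmetric bilinear form. Both $\mathfrak k$ and $\mathfrak d$ turn the Dirac solution into an exact solution, and $\mathfrak k\#\mathfrak k=0$. Therefore g is a sum of $(\chi_2^2-\chi_2)\mathfrak d\#\mathfrak d$, $\ 2\chi_1\chi_2\,\mathfrak d\#\mathfrak k$, and terms bounded by $c_0|d\chi_1||\mathfrak k|$ and $c_0|d\chi_2||\mathfrak d|$. Consequently

$$|g|\le c_0K^{-1}r_p^2e^{-s/2}\ \text{ on }B_p,\qquad g=0\ \text{ outside the balls }B_p. \tag{3.2}$$

The formulas and Lemma 3.1 also give

$$|\Phi_G|=\phi_\Theta+\chi_2r_p(\coth s-1)-(1-\chi_1)\eta_p\quad\text{on }B_p, \tag{3.3}$$

and $|\Phi_G|=\phi_\Theta$ elsewhere. Finally, there is a real 1-form β with

$$|\beta|\le c_0\ell^{-1}\quad\text{and}\quad|d_{A_G}\Phi_G-\beta\,\Phi_G|\le c_0\ell^{-2}. \tag{3.4}$$

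Indeed, take β = 0 on the balls s < 4, where $|d_{A_G}\Phi_G|\le c_0r_p^2$. At any other point x take $\beta=d\phi_\Theta/\phi_\Theta$. The first bound holds there because $\phi_\Theta$ is positive and harmonic on B(x,ρ/2). The second holds because the only remaining terms come from $\chi_2\mathfrak d$ and are $O(r_p^2e^{-s})$.

### c) The choice of the set Θ

**Proposition 3.2**: *Given K ≥ 1, there is $\kappa_K$ for which the following holds. Let φ and δ be as in Theorem 1.1. There is a set Θ of N points that obeys (1.4), with $\phi_\Theta$ being $\kappa_K$-close to φ. Moreover, if $\phi(x)\delta(x)\ge\kappa_K$, then $|x-p|\ge\max(\delta(x)/4,\,K/r_p)$ for all p ∈ Θ.*

*Proof*: The proof has four steps. It uses a parameter Λ ≥ 1, which is fixed in Step 4, and the number $L=10^{-4}\Lambda^{-2}$. The constants $c_0$ do not depend on Λ.

<u>Step 1</u>: This step replaces φ by a profile whose reciprocal varies slowly. Let ζ be a smooth radial probability density supported in the unit ball. The smooth profile $\phi_0=\zeta*\phi$ equals φ where δ > 1. It is 1-close to φ because $\phi\le\phi_0\le M_1\phi\le1$. Define ψ by

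$$\frac1{\psi(x)}=\min_y\Big(\frac1{\phi_0(y)}+L|x-y|\Big). \tag{3.5}$$

Then $\phi_0\le\psi\le1$, ψ is positive, and 1/ψ is L-Lipschitz.

*The function ψ is subharmonic.* It suffices to find, at each $x_0$, a smooth local function that touches ψ from below at $x_0$ and has non-negative Laplacian there. Let $y_0$ be a minimizer for $x_0$. If $y_0=x_0$, use $\phi_0$. Otherwise write $x_0-y_0=R\,\mathbf e$ with $|\mathbf e|=1$ and R > 0. Minimality gives $\nabla(1/\phi_0)(y_0)=L\mathbf e$. Put

$$R'=\frac1{L\phi_0(y_0)},\qquad z=y_0-R'\mathbf e,\qquad k=\frac{R'}{R+R'}.$$

Taking y = z + k(x−z) in (3.5) shows that $1/\psi\le q_1+q_2$, with equality at $x_0$, where

$$q_1(x)=1/\phi_0\big(z+k(x-z)\big),\qquad q_2(x)=L(1-k)|x-z|.$$

Both $1/q_1$ and $1/q_2$ are subharmonic near $x_0$; equivalently, $\Delta q_i\le2|\nabla\ln q_i|^2q_i$. At $x_0$, both $\nabla\ln q_1$ and $\nabla\ln q_2$ equal $\mathbf e/(R+R')$. So $q_1+q_2$ obeys the same inequality at $x_0$, and $1/(q_1+q_2)$ is the required function.

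*For all t > 0,*

$$\psi\le\max\big(M_t\phi_0,\ 18/(Lt)\big). \tag{3.6}$$

To see this, let y be a minimizer for x, and put $j=|x-y|/t$ and $m=M_t\phi_0(x)$. If j ≥ ½, then ψ(x) ≤ 2/(Lt). If j < ½, the Poisson formula gives $\phi_0(y)\le m(1+j)(1-j)^{-2}$. Hence ψ(x) ≤ 6m, and $1/\psi(x)\ge(1-3j)/m+Ljt$. The second bound gives ψ(x) ≤ m when m ≥ 3/(Lt), and the first covers the remaining case.

Taking t = δ/2 in (3.6) shows that

$$\psi=\phi\quad\text{where }\phi\delta\ge36/L. \tag{3.7}$$

In particular ψ = φ outside a compact set. So $\psi=1-U^{\mu_1}$ with $\mu_1$ compactly supported and of mass N. By (3.6), ψ is $c_0/L$-close to φ.

<u>Step 2</u>: This step moves $\mu_1$ to a well separated set. Put b = Λ/ψ, which is $10^{-4}$-Lipschitz. With t = 20b(x), one has $\psi-\psi(x)\le4Lt\psi(x)^2$ on B(x,2t). By (2.1), $\mu_1(B(x,t))\le2t\,(M_{2t}\psi-\psi)(x)$. Thus

$$\mu_1\big(B(x,20b(x))\big)\le3200L\Lambda^2<1. \tag{3.8}$$

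For u ∈ [−½,½], the quadratic spline weights $\frac12(\frac12-u)^2,\ \frac34-u^2,\ \frac12(\frac12+u)^2$ on the points −1, 0, 1 have mean u and variance ¼. Let τ(y) be the power of 2 in (b(y)/2, b(y)]. Products of these weights give a probability measure $\pi_y$ on the lattice τ(y)ℤ³. It is supported within 3τ(y) of y, and it has mean y and covariance $\frac14\tau(y)^2$ times the identity.

Put $\mu_2=\int\pi_y\,d\mu_1(y)$, and let S be its support, a finite set. If $\pi_y$ charges z, then |y−z| < 4b(z) and b(y) is within one percent of b(z). So (3.8) shows that each atom of $\mu_2$ has mass at most 1. Furthermore,

$$\operatorname{dist}(z,\operatorname{supp}\mu_1)\le4b(z)\quad\text{and}\quad|z-z'|\ge b(z)/3\qquad\text{for distinct }z,z'\in S. \tag{3.9}$$

For the second bound, suppose |z−z′| ≤ b(z). The two points then lie in nested lattices, and the finer one has spacing at least b(z)/3.

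*The function $\psi_2=1-U^{\mu_2}$ is $c_0$-close to ψ.* Fix x and t, and write d = |x−y| and τ = τ(y). By (2.1), the two required inequalities follow by integrating

$$M_tU^{\pi_y}(x)\le\frac1d+\mathfrak e(y),\qquad\frac1{\max(t,d)}\le U^{\pi_y}(x)+\mathfrak e(y) \tag{3.10}$$

against $\mu_1$, provided that $\int\mathfrak e\,d\mu_1\le c_0/t$. There are three cases.

- If d ≤ 6τ, take 𝔢 = 1/t. These y have total mass at most 1, by (3.8).
- If 6τ < d ≤ t/2, take 𝔢 = 0. This works because $M_tU^{\pi_y}\le1/t\le1/d$ and $U^{\pi_y}(x)\ge2/(3d)\ge1/t$.
- If d > 6τ and d > t/2, take $\mathfrak e=c_0\tau^3d^{-4}$. Taylor's theorem gives $|U^{\pi_y}(x)-1/d|\le\mathfrak e$, since the quadratic term is a multiple of the Laplacian of a harmonic function.

In the last case $\mathfrak e(y)\le c_0\int_{B(y,\tau)}|x-y'|^{-4}dy'$, and |x−y′| ≥ t/3 on this ball. For each y′, the set of y with |y−y′| < τ(y) has mass at most 1, by (3.8). Fubini's theorem bounds the contribution of this case by $c_0\int_{|y'|\ge t/3}|y'|^{-4}dy'\le c_0/t$.

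<u>Step 3</u>: This step rounds the masses of $\mu_2$ to 0 or 1. Call a mass *fractional* if it lies in (0,1). Enclose S in a cube, and subdivide dyadically until each cube holds at most one point of S. Process the cubes from the smallest to the largest, so that a cube has at most 20 fractional masses once it is processed.

When the turn of a cube Q comes, it holds at most 160 fractional masses. The polynomials of degree at most 3 form a space of dimension 20. So while more than 20 masses in Q are fractional, some non-zero signed measure on those points annihilates all such polynomials. Add the multiple of it that first makes one of the masses 0 or 1, and repeat. The total change $\alpha_Q$ made in Q has variation at most 160 and annihilates these polynomials.

At the end, at most 20 fractional masses remain and their sum is an integer. Round them so as to preserve the sum. The result is the counting measure $\mu_3$ of a set Θ ⊂ S with N points.

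Let f be a C⁴ function supported in a ball of radius R. Then

$$\Big|\int f\,d(\mu_3-\mu_2)\Big|\le c_0\big(\sup|f|+R^4\sup|\nabla^4f|\big). \tag{3.11}$$

Indeed, at most $c_0(R/a)^3$ cubes of side a ≤ R meet the ball, and each has $|\int f\,d\alpha_Q|\le c_0a^4\sup|\nabla^4f|$. The sum over these dyadic a gives the second term. Once these cubes are processed, the ball holds at most $c_0$ fractional masses. Only those can change later, which gives the first term.

Let $\zeta_t=t^{-3}\zeta(\cdot/t)$. The j'th derivatives of $U^{\zeta_t}$ at y are $O((t+|y|)^{-1-j})$. Split $U^{\zeta_t}(x-\cdot)$ by a dyadic partition of unity into pieces supported in the balls $B(x,2^{i}t)$ with i ≥ 1. By (3.11), the i'th piece contributes at most $c_02^{-i}/t$. Thus $|\zeta_t*(\phi_\Theta-\psi_2)|\le c_0/t$. Both functions satisfy $f\le\zeta_t*f\le M_tf$, so they are $c_0$-close.

<u>Step 4</u>: By Steps 2 and 3, $\phi_\Theta$ is $c_*$-close to ψ, with $c_*$ independent of Λ. Fix $\Lambda=6\max(c_*,K)$. Given p ∈ Θ, take t = b(p)/3. Then $M_t\phi_\Theta(p)=r_p-1/t$ by (3.9), and so

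$$\psi(p)\le r_p+3c_*\psi(p)/\Lambda.$$

Hence $r_p\ge\psi(p)/2$, which gives $K/r_p\le b(p)/3$. Together with (3.9), this proves (1.4). Step 1 shows that $\phi_\Theta$ is close to φ with a constant that depends only on K.

Finally, suppose that $\phi(x)\delta(x)\ge\kappa_K$ with $\kappa_K$ large, and write δ = δ(x). By Harnack's inequality and (3.7), ψ = φ on B(x,δ/2). So this ball misses the support of $\mu_1$, and $b(x)=\Lambda/\phi(x)\le\delta/100$. For p ∈ Θ, it follows from (3.9) that

$$\delta/2\le|x-p|+4b(p),\qquad b(p)\le\delta/100+10^{-4}|x-p|.$$

These give |x−p| ≥ δ/4 and then $|x-p|\ge b(p)\ge K/r_p$. ∎

## 4. Deformation to a true solution

### a) The deformation equation

Here ∇ is the covariant derivative of $A_G$. Regard a pair h = (𝔞,η) as a map to ℝ⁴ ⊗ 𝔰𝔲(2), and define

$$\mathcal Dh=\big(*d_{A_G}\mathfrak a-d_{A_G}\eta+[\Phi_G,\mathfrak a],\ \ *d_{A_G}*\mathfrak a+[\Phi_G,\eta]\big)=\gamma_i\nabla_ih+[\Phi_G,h].$$

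The $\gamma_i$ are constant, anticommuting, skew matrices with square −1 and $\gamma_1\gamma_2=\gamma_3$. View g and h#h as pairs with second component zero. Then $(A_G,\Phi_G)+h$ solves the left equation in (1.1) provided that

$$\mathcal Dh+h\#h+g=0. \tag{4.1}$$

Put $P=\nabla^\dagger\nabla-(\operatorname{ad}\Phi_G)^2$ and $\mathcal E(u)=|\nabla u|^2+|[\Phi_G,u]|^2$. For an 𝔰𝔲(2) valued 1-form 𝔟, put $\Gamma(\mathfrak b)u=\gamma_i[\mathfrak b_i,u]$. The Weitzenböck formulas (see Section 4a of [T]) are

$$\mathcal D\mathcal D^\dagger=P+\Gamma(g),\qquad\mathcal D^\dagger\mathcal D=P+\Gamma(2d_{A_G}\Phi_G+g). \tag{4.2}$$

Also, for any u,

$$-\tfrac12\Delta|u|^2+\mathcal E(u)=\langle u,Pu\rangle. \tag{4.3}$$

### b) The linear equation

Let $V_p$ equal $r_p^2$ on the core about p and zero elsewhere, and put $V=\sum_pV_p$. Let θ ∈ (0,1] be the absolute constant that is fixed in Section 5a. Let G(x,y) be the Green's function of −Δ + θV on ℝ³. It obeys $0<G\le(4\pi|x-y|)^{-1}$. The function $1-\int G(\cdot,y)\theta V(y)dy$ is annihilated by −Δ + θV and tends to 1 at infinity. The maximum principle therefore gives

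$$\int G(x,y)\,\theta V(y)\,dy\le1. \tag{4.4}$$

Choose λ > 0 with $\lambda\int|g|\le1/K$. Let 𝕎 be the Banach space of measurable pairs w for which

$$\|w\|=\sup\ell^2|w|+\sup_x\int G(x,y)|w|(y)\,dy+\lambda\int|w|$$

is finite. The last term serves only to make w integrable.

**Lemma 4.1**: $\|g\|\le c_0/K$.

*Proof*: By (3.2), only the middle term needs an argument. Let $f_p$ equal $r_p^2e^{-s/2}$ on $B_p$ and zero elsewhere. Choose $m_p\le c_0$ so that $f_p-m_pV_p$ has integral zero. By Newton's theorem, the decaying solution to $-\Delta z_p=f_p-m_pV_p$ vanishes outside $B_p$, and it is bounded by $c_0$. The balls $B_p$ are disjoint, so $z=\sum z_p$ is also bounded by $c_0$. Since

$$\sum_pf_p=(-\Delta+\theta V)z+\sum_p(m_p-\theta z)V_p,$$

it follows from (4.4) that $\int G(x,\cdot)\sum f_p\le c_0+c_0/\theta$. ∎

**Proposition 4.2**: *There is a linear map that assigns to each w ∈ 𝕎 a solution u to Pu = w. This solution is locally in $L^p_2$ for all finite p, and $h=\mathcal D^\dagger u$ obeys*

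$$\sup|u|+\sup\ell|h|+\Big(\sup_x\int G(x,\cdot)|h|^2\Big)^{1/2}+\Big(\lambda\int|h|^2\Big)^{1/2}\le c_0\|w\|.$$

This proposition is proved in Section 5.

### c) The fixed point

Let u and h be obtained from w by Proposition 4.2. By (4.2), h solves (4.1) when w is a fixed point of

$$\mathcal T(w)=-g-\Gamma(g)u-h\#h.$$

Lemma 4.1, Proposition 4.2 and the Cauchy–Schwarz inequality give $\|\mathcal T(0)\|\le c_0/K$ and

$$\|\mathcal T(w)-\mathcal T(w')\|\le c_0\big(K^{-1}+\|w\|+\|w'\|\big)\|w-w'\|.$$

For large K, the map 𝒯 is thus a contraction of a ball of radius $c_0/K$ in 𝕎. Its fixed point gives a solution to (4.1) with

$$|h|\le\frac{c_0}{K\ell}. \tag{4.5}$$

This solution is bounded, so elliptic regularity makes it smooth. Set $(A,\Phi)=(A_G,\Phi_G)+h$.

### d) Proof of Theorem 1.5

<u>Step 1</u>: By (3.3), (4.5) and Lemma 3.1,

$$|\Phi|-\phi_\Theta=\chi_2r_p(\coth s-1)+O\big((K\ell)^{-1}\big), \tag{4.6}$$

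where the first term on the right is absent outside the balls $B_p$. Thus |Φ| → 1 at infinity, and (A,Φ) is a monopole. Compare the limits of $t(1-M_t|\Phi|)$ and $t(1-M_t\phi_\Theta)$. By Lemma 2.1, the charge differs from N by at most $c_0/K$, so it equals N.

Since $\coth s-1\le\frac1s-\frac1{1+s}$, the first term on the right of (4.6) lies between 0 and 1/ρ − 1/ℓ. Therefore

$$\phi_\Theta-\frac{c_0}{K\rho}\le|\Phi|\le\phi_\Theta+\frac1\rho. \tag{4.7}$$

<u>Step 2</u>: The upper bound in (4.7), together with (2.1), gives $|\Phi|\le M_t\phi_\Theta+1/t$. The other half of (1.3) needs a lower bound on the mass of each core.

By (3.1) and (4.5), the means of |Φ| over the spheres s = 1 and s = ½ differ by at least $c_1r_p$, where $c_1\in(0,1)$ is absolute. By (2.1), the core about p therefore has $\mu_\Phi$ mass at least $c_1$.

Let x be a point with $\phi_\Theta(x)>0$, and let p be a nearest point of Θ. Then $\rho(x)\ge1/(2r_p)$, because $\phi_\Theta<0$ where s < ½. So the core about p lies in B(x,3ρ). Now (2.1) and (4.7) give, for large K,

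$$M_t|\Phi|(x)\ge\phi_\Theta(x)-\frac{c_0}{K\rho}+c_1\Big(\frac1{3\rho}-\frac1t\Big)\ge\phi_\Theta(x)-\frac1t.$$

The same conclusion is trivial where $\phi_\Theta\le0$. This proves the first bullet of Theorem 1.5.

<u>Step 3</u>: Let x be as in the second bullet, and write ρ = ρ(x) and $m=\phi_\Theta(x)$. By Lemma 3.1, mρ ≥ K/20. The ball B(x,3ρ/4) misses every $B_p$, so $(A_G,\Phi_G)$ is reducible there and $\phi_\Theta$ is positive and harmonic. On B(x,ρ/2), the function $\phi_\Theta$ is thus comparable to m, and its j'th derivatives are $O(m\rho^{-j})$.

Write $h=h_L+h_T$ for the parts along $\hat\sigma$ and orthogonal to it. Equation (4.1) splits as

$$\mathcal Dh_L=-h_T\#h_T,\qquad\mathcal Dh_T=-2h_L\#h_T. \tag{4.8}$$

On a ball of radius 1/m, after rescaling and in a radial gauge, the coefficients of 𝒟 are uniformly smooth and h is bounded by 1. Interior elliptic estimates give, for y ∈ B(x,0.4ρ),

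$$|\nabla h|(y)\le c_0m/\rho,\qquad|\nabla h_T|(y)\le c_0m\sup_{B(y,1/m)}|h_T|. \tag{4.9}$$

Apply $\mathcal D^\dagger$ to the right equation in (4.8), and use (4.2), (4.5) and (4.9). Since $\mathcal E(h_T)\ge|\nabla h_T|^2+c_0^{-1}m^2|h_T|^2$, the result is

$$|\langle h_T,Ph_T\rangle|\le c_0\rho^{-1}\big(m|h_T|^2+|h_T||\nabla h_T|\big)\le c_0(m\rho)^{-1}\mathcal E(h_T).$$

For large K, (4.3) then gives $\Delta|h_T|^2\ge c_0^{-1}m^2|h_T|^2$. Compare $|h_T|^2$ with the radial solution of the corresponding equation on balls of radius ρ/10, and then use (4.9). This yields

$$m|h_T|+|\nabla h_T|\le c_0\rho^{-2}e^{-m\rho/c_0}\quad\text{on }B(x,0.2\rho). \tag{4.10}$$

On $h_L$, the operator 𝒟 has constant coefficients. So (4.5), (4.8), (4.10) and the Schauder estimates give $|\nabla h_L|(x)\le c_0\rho^{-2}$. At x,

$$*F_A=d_A\Phi=\hat\sigma\,d\phi_\Theta+\nabla\eta+\phi_\Theta[\mathfrak a,\hat\sigma]+[\mathfrak a,\eta].$$

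The component along $\hat\sigma$ is $d\phi_\Theta+O(\rho^{-2})$, and the orthogonal part is $O(\rho^{-2}e^{-m\rho/c_0})$. Moreover |Φ| ≥ m/2, $\ |\sigma-\hat\sigma|\le c_0|h_T|/m$ and $|F_A|\le c_0m/\rho$. The same two estimates therefore hold with σ in place of $\hat\sigma$. Since $\langle\sigma\,d_A\Phi\rangle=d|\Phi|$, the second bullet follows once $K\ge c_0$. ∎

### e) Proof of Theorem 1.1

Fix K as in Theorem 1.5; from now on $c_0$ may depend on it. Take Θ from Proposition 3.2, and let (A,Φ) be the monopole that Theorem 1.5 provides. Transitivity of closeness gives the first bullet. Since $M_\delta\phi=\phi$, it also gives $|\Phi|\le\phi+c_0/\delta$. Now fix x with δ = δ(x) > 0.

Suppose first that $\phi(x)\delta\le16\kappa_K$. Then $\phi(x)-|\Phi|(x)\le c_0/\delta$ trivially. Harnack's inequality gives $|\Phi|\le c_0/\delta$ on B(x,δ/2), and so $|F_A|(x)\le c_0\delta^{-2}$ by (2.2).

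Suppose next that $\phi(x)\delta>16\kappa_K$. By Proposition 3.2, ρ(x) ≥ δ/4 and the second bullet of Theorem 1.5 applies at x. The functions φ and $\phi_\Theta$ are $\kappa_K$-close and are both harmonic on B(x,δ/4). Hence $|\phi-\phi_\Theta|\le8\kappa_K/\delta$ on B(x,δ/8). In particular $\phi_\Theta(x)\ge\phi(x)/2$ and $|d\phi-d\phi_\Theta|(x)\le c_0\delta^{-2}$. The part of $*F_A$ orthogonal to σ has norm $|[\sigma,F_A]|$. So the bounds of Theorem 1.5 give all the remaining assertions. ∎

### f) Proofs of Theorems 1.2, 1.3 and 1.4

Let $\kappa_0$ be the constant from Theorem 1.1.

**Proof of Theorem 1.2**: The function φ = max(v, 1 − N/|x|) is the profile of the uniform mass N measure on the sphere of radius N/(1−v). It is $N^{-1}$-Lipschitz. Apply Theorem 1.1 to it. Where $\delta\ge N^{1/2}$, the displayed estimate follows from the second bullet of that theorem. Elsewhere $\phi\le2N^{-1/2}$, and the first bullet with $t=N^{1/2}$ gives $|\Phi|\le(3+\kappa_0)N^{-1/2}$. The assertion for $v=N^{-1/2}$ follows from the third bullet, since φ ≥ v.

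Now let v = 0. Put $N_\varepsilon=N/(1-\varepsilon)$ and $y=4\kappa_0\varepsilon^{-1}(1-\varepsilon)^{-1}$. Where |x| ≥ N,

$$\phi-\varepsilon=(1-\varepsilon)(|x|-N_\varepsilon)/|x|.$$

If $|x|\ge N_\varepsilon+y$, then δ ≥ ε|x|. So $(\phi-\varepsilon)\delta>\kappa_0$ and |Φ| > ε. Thus $R_\varepsilon\le N_\varepsilon+y$.

If $N_\varepsilon-N\ge2y$, then δ ≥ ε|x|/2 on the sphere $|x|=N_\varepsilon-y$. So $(\varepsilon-\phi)\delta>\kappa_0$ there, and the maximum principle gives |Φ| < ε inside this sphere. If instead $N_\varepsilon-N<2y$, use that $|\Phi|\le\kappa_0/y<\varepsilon$ where |x| ≤ N − y. In both cases $r_\varepsilon\ge N_\varepsilon-3y$. Finally, $r_\varepsilon\le R_\varepsilon$ by definition, and $r_\varepsilon\le\hat r_\varepsilon\le N_\varepsilon$ by Lemma 2.1. ∎

**Proof of Theorem 1.3**: Section 2c gives everything except the upper bound. Apply Theorem 1.1 to $\phi_\Omega(\cdot/N)$, and fix t > 0. If dist(x,∂Ω) ≥ t, then the error at x is at most $\kappa_0/(Nt)$. Otherwise $0\le\phi_\Omega(x)\le\omega(t)$, and closeness gives

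$$0\le|\Phi|(Nx)\le\omega(2t)+\kappa_0/(Nt)\le2\omega(t)+\kappa_0/(Nt).$$

Take the infimum over t. ∎

**Proof of Theorem 1.4**: Let ν be a compactly supported probability measure, and apply Theorem 1.1 to $\phi_N=\phi(\cdot/N)$. Closeness gives

$$\big||\Phi|-\phi_N\big|\le(M_t\phi_N-\phi_N)+(M_t|\Phi|-|\Phi|)+\kappa_0/t.$$

By (2.1) and Lemma 2.1, each bracket has integral $\frac{2\pi}3Nt^2$ over ℝ³. Integrate over a ball of radius N, take $t=N^{2/3}$, and rescale. This proves the upper bound. The lower bound was proved in Section 2d.

Next let $1-U^\nu$ be any profile of charge at most 1. Take $(1-N^{-1})\nu$ restricted to B(0,N), and complete it to a probability measure $\nu_N$ by adding a uniform measure on ∂B(0,N). Then $U^{\nu_N}\le1$, and $U^{\nu_N}\to U^\nu$ in $L^1_{loc}$. The bound just proved is uniform in the measure, so $1-U^\nu$ is a limit of the required kind.

Conversely, Lemma 2.1 writes $|\Phi_N|(N\cdot)$ as $1-U^{\nu_N}$ with $\nu_N$ a probability measure. A subsequence converges vaguely to a measure ν of mass at most 1. The potential of a test function is continuous and vanishes at infinity, so $U^{\nu_N}\to U^\nu$ as distributions along this subsequence. Any $L^1_{loc}$ limit therefore equals $1-U^\nu$ almost everywhere. This function is non-negative, being the limit of its own means over small balls. ∎

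## 5. Proof of Proposition 4.2

### a) A weighted inequality on the cores

Let $\mathcal B$ be the core about p, rescaled to be the unit ball. There $(A_G,\Phi_G)$ is the r = 1 version of (3.1), and

$$\|u\|_{L^4(\mathcal B)}^2\le c_0\int_{\mathcal B}\mathcal E(u). \tag{5.1}$$

If this failed, Rellich's theorem would produce a non-zero parallel section. Such a section commutes with the curvature. This is impossible, because the components of the curvature of (3.1) at the center span 𝔰𝔲(2).

For any x and any θ ≤ 1, the function G(x,·) is a positive supersolution of −Δ + 1 on the concentric ball of radius 4. The weak Harnack inequality ([GT], Theorem 8.18) bounds the $L^q$ norm of a non-negative supersolution by its infimum when q < 3. Apply it to the truncations min(G(x,·), k) and let k → ∞ to get

$$\|G(x,\cdot)\|_{L^2(\mathcal B)}\le c_0\inf_{\mathcal B}G(x,\cdot).$$

Combine this with (5.1) and the Cauchy–Schwarz inequality, undo the rescaling, and sum over the cores. The result is

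$$\int G(x,\cdot)\,V|u|^2\le c_2\int G(x,\cdot)\,\mathcal E(u), \tag{5.2}$$

with $c_2\ge1$ an absolute constant that does not depend on θ. Fix $\theta=1/c_2$.

### b) Integral bounds

Let w ∈ 𝕎. Then $w\in L^1\cap L^\infty\subset L^{6/5}$. Complete the compactly supported smooth pairs in the norm $(\int\mathcal E(u))^{1/2}$. By the Kato and Sobolev inequalities, this completion embeds in L⁶. The Riesz representation theorem gives a unique u in it with Pu = w. This u depends linearly on w, is locally in $L^p_2$ for all finite p, and obeys

$$\int\mathcal E(u)=\int\langle u,w\rangle. \tag{5.3}$$

Kato's inequality gives −Δ|u| ≤ |w|, and hence $4\pi|u|\le U^{|w|}$. So |u| is bounded and tends to zero at infinity.

Add $\frac12\theta V|u|^2$ to both sides of (4.3) and apply G. The terms 𝓔(u), ⟨u,w⟩ and V|u|² are integrable and locally bounded, and |u|² decays, so this gives

$$\tfrac12|u|^2(x)+\int G(x,\cdot)\mathcal E(u)=\int G(x,\cdot)\langle u,w\rangle+\tfrac\theta2\int G(x,\cdot)V|u|^2.$$

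By (5.2), the last term is at most half of the integral on the left. Therefore

$$|u|^2(x)+\int G(x,\cdot)\mathcal E(u)\le2\|w\|\sup|u|.$$

It follows that sup|u| ≤ 2‖w‖ and $\int G(x,\cdot)\mathcal E(u)\le4\|w\|^2$. Also, (5.3) gives $\lambda\int\mathcal E(u)\le2\|w\|^2$. Since $|h|^2\le c_0\mathcal E(u)$, these bound every term in Proposition 4.2 except sup ℓ|h|.

### c) The pointwise bound

Fix x and rescale so that ℓ(x) = 4. Then 1 ≤ ℓ ≤ 7 on B(x,3), and so |w| ≤ ‖w‖ there. Testing (4.3) against a cutoff function gives

$$\int_{B(x,2)}|h|^2\le c_0\|w\|^2. \tag{5.4}$$

Put $w'=\mathcal Dh=w+\Gamma(g)u$. Then $|w'|\le c_0\|w\|$ on B(x,3). For smooth h,

$$\langle h,\mathcal D^\dagger w'\rangle=|w'|^2+\operatorname{div}J,\qquad J_i=\langle h,\gamma_iw'\rangle.$$

By (3.2) and (3.4), the curvature term in $\mathcal D^\dagger\mathcal D$ obeys

$$|\langle h,\Gamma(2d_{A_G}\Phi_G+g)h\rangle|\le c_0|h|\,|[\Phi_G,h]|+c_0|h|^2\le\tfrac12\mathcal E(h)+c_0|h|^2.$$

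This estimate is the reason that no upper bound on $\ell|\Phi_G|$ is needed. Now (4.2) and (4.3) give

$$-\Delta|h|^2+\mathcal E(h)\le c_0|h|^2+2|w'|^2+2\operatorname{div}J. \tag{5.5}$$

By approximation, (5.5) holds weakly for the h at hand, which is locally in $L^p_1$ for all finite p.

Test (5.5) against a cutoff function and use (5.4). This bounds $\int_{B(x,3/2)}\mathcal E(h)$ by $c_0\|w\|^2$. The Kato and Sobolev inequalities then bound the L⁶ norm of h on B(x,3/2) by $c_0\|w\|$.

Finally, test (5.5) against χ/|x−·|, where χ is a cutoff function that equals 1 on B(x,1) and is supported in B(x,3/2). This gives

$$|h|^2(x)\le c_0\|w\|^2+c_0\int_{B(x,3/2)}\Big(\frac{|h|^2}{|x-y|}+\frac{\|w\|\,|h|}{|x-y|^2}\Big)dy.$$

Locally, $|x-\cdot|^{-1}$ is in $L^{3/2}$ and $|x-\cdot|^{-2}$ is in $L^{6/5}$. So Hölder's inequality and the L⁶ bound show that the right side is at most $c_0\|w\|^2$. Undoing the rescaling gives $\ell(x)|h|(x)\le c_0\|w\|$. ∎

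## References

[A] N. Aronszajn, *A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order*, J. Math. Pures Appl. **36** (1957) 235–249.

[BF] J. Beck and T. Fiala, *"Integer-making" theorems*, Discrete Appl. Math. **3** (1981) 1–8.

[Bol] S. Bolognesi, *Multi-monopoles and magnetic bags*, Nucl. Phys. **B752** (2006) 93–123.

[GT] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer 1983.

[HPS] D. Harland, S. Palmer and C. Sämann, *Magnetic domains*, arXiv:1204.6685.

[JT] A. Jaffe and C. H. Taubes, *Vortices and Monopoles*, Birkhäuser 1980.

[LW] K.-M. Lee and E. J. Weinberg, *BPS magnetic monopole bags*, Phys. Rev. **D79** (2009) 025013.

[M] N. S. Manton, *Monopole planets and galaxies*, arXiv:1111.2934.

[PS] M. K. Prasad and C. M. Sommerfield, *Exact classical solution for the 't Hooft monopole and the Julia–Zee dyon*, Phys. Rev. Lett. **35** (1975) 760–762.

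[RT] J. Rauch and M. Taylor, *Potential and scattering theory on wildly perturbed domains*, J. Funct. Anal. **18** (1975) 27–59.

[SW] W. Sun and W. Wang, *Bolognesi's conjecture for nonnegative-charge iterated magnetic bags*, arXiv:2611.34557.

[T] C. H. Taubes, *Magnetic bag like solutions to the SU(2) monopole equations on ℝ³*, arXiv:1302.5314.

[U] K. K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. **83** (1982) 31–42.

[Y] R. S. Yulmukhametov, *Approximation of subharmonic functions*, Anal. Math. **11** (1985) 257–282.
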